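\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Singular points of the Hermitian two-matrix model:\\ non-intersecting paths and critical time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
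We study the zeros of the limiting eigenvalue density in the Hermitian two-matrix model with arbitrary polynomial potentials. This model has long been expected to produce the singularities $x^{q/p}$ of all $(p,q)$ minimal models. We prove that it does not. At most six sheets of the spectral curve can meet at a point of the spectrum, and every number from one to six occurs. The exponents with which the density can vanish belong to an explicit list, which excludes every $(p,q)$ singularity with $p,q\geq 4$. The same method applies to the external source model with any finite number of distinct source eigenvalues. We join the two spectra by non-intersecting paths and examine the spectral curve at a critical time, when the order of a branch point jumps. The argument rests on a formula that expresses the mixed resolvent of the two matrices through the exponential of an integral over the paths.
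\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}

The Hermitian two-matrix model is the probability measure
\begin{equation}\label{model}
\frac{1}{Z_n}\,e^{-n\Tr\left(V(M_1)+W(M_2)-M_1M_2\right)}\,dM_1\,dM_2
\end{equation}
on pairs of $n\times n$ Hermitian matrices. Here $V$ and $W$ are real polynomials of even degree with positive leading coefficients, not both quadratic. We ask in which ways the limiting eigenvalue density of $M_1$ can vanish.

For a single matrix the answer is classical. The exponent is $2k$ at an interior zero and $2k+\frac12$ at an endpoint \cite{DKM}. For two matrices much more is expected. Following a proposal of Douglas, Daul, Kazakov and Kostov \cite{DKK} found, for all coprime $p$ and $q$, potentials whose planar equations have a solution with a singularity $x^{q/p}$. They noted that their potentials for $(p,p+1)$ are bounded below when $p$ is even, and proposed these as a non-perturbative definition of the model. The belief that the two-matrix model describes all $(p,q)$ minimal models also motivates its rigorous study, see \cite[Section 1]{DKMo}.

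Singular points of \eqref{model} have been analyzed for special potentials. The case of even $V$ and even quartic $W$ is treated in \cite{DK,DKMo}, and an interior square root zero was found in \cite{DG}. For quadratic $V$, the matrix $M_1$ is a Gaussian perturbation of a one-matrix model, which is the setting of \cite{CKLW}. The $(3,4)$ point was recently analyzed in \cite{DHL}, for an analytic continuation of the quartic model. The closest result to ours is due to Mart\'{\i}nez-Finkelshtein and Silva \cite{MS}. They consider the model in which $M_2$ is a fixed matrix with two distinct eigenvalues, so that the spectral curve is a cubic. Under an additional assumption they show that the only exponents besides integers and half-integers are $\frac13$ and $\frac53$.

Here we treat all $V$ and $W$, with no assumption of convexity, symmetry or connected support. We find that almost none of the $(p,q)$ singularities can occur.

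Our argument has a parallel in the mechanism found by Kuijlaars, Mart\'{\i}nez-Finkelshtein and Wielonsky \cite{KMW} for non-intersecting squared Bessel paths. There the density of the paths at time $t$ is read off from a Riemann surface. At one critical time branch points merge, three sheets meet, and this dictates the local behavior. We use the meeting of sheets as an obstruction. The eigenvalues of $M_1$ and $M_2$ are the starting and ending points of non-intersecting Brownian paths. If too many sheets met at time $0$, or at a later critical time, the paths would cover a part of space-time twice. The Riemann--Hilbert analysis of \cite{KMW} is not needed for this.

We work directly with $n=\infty$. For a monomial $P$ in non-commuting variables put $\partial_AP=\sum_{P=P_1AP_2}P_1\otimes P_2$, and extend by linearity.

\begin{definition}
A \emph{positive solution} is a pair $(A,B)$ of bounded self-adjoint elements of a von Neumann algebra with a faithful normal tracial state $\tau$, such that the loop equations
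\begin{align}
\tau\big((V'(A)-B)P\big)&=\tau\otimes\tau(\partial_AP),\label{loopA}\\
\tau\big((W'(B)-A)P\big)&=\tau\otimes\tau(\partial_BP)\label{loopB}
\end{align}
hold for all polynomials $P$ in $A$ and $B$.
\end{definition}

Every limiting eigenvalue distribution of $M_1$ is the law of $A$ in a positive solution, see Proposition~\ref{prop:limit}. We write $\mu$ and $\nu$ for the laws of $A$ and $B$, and
\begin{equation}\label{XY}
G_\mu(x)=\int\frac{d\mu(s)}{x-s},\qquad Y(x)=V'(x)-G_\mu(x),\qquad X(y)=W'(y)-G_\nu(y).
\end{equation}
The open upper and lower half-planes are denoted by $\C_\pm$.

\subsection{Statement of results}

By Lemma~\ref{lem:curve} below, $Y$ is algebraic and $\mu$ has a continuous density $\rho$, supported on finitely many intervals. For $x_0\in\supp\mu$, let $\ell(x_0)$ be the least positive integer $\ell$ such that $Y(x)$ is a convergent power series in $(x-x_0)^{1/\ell}$ for $x\in\C_+$ near $x_0$. This is the number of sheets that meet at $x_0$. If $\rho(x_0)=0$, then on each side of $x_0$ the density either vanishes identically or behaves like $c|x-x_0|^a$ with $c>0$. We call $a$ the \emph{exponent} on that side.

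\begin{theorem}\label{thm:main}
Let $V$ and $W$ be real polynomials of degree at least two, not both quadratic, and let $\mu$ be the law of $A$ in a positive solution. In particular, $\mu$ can be any limiting eigenvalue distribution of $M_1$ in \eqref{model}. Then $\rho$ is real analytic wherever it is positive. If $x_0\in\supp\mu$ and $\rho(x_0)=0$, the following hold.
\begin{enumerate}
\item[\rm (a)] $\ell(x_0)\leq 6$.
\item[\rm (b)] If $x_0$ is an endpoint of the support, the exponent is $k/2$ with $k$ odd, or $k/3$ with $k$ even and not divisible by $3$.
\item[\rm (c)] If $x_0$ is an interior point, the two exponents $a\leq b$ satisfy
\[
a=b\in\left\{\tfrac13,\tfrac25,\tfrac53\right\}\cup\{2,4,6,\dots\},
\qquad\text{or}\qquad
a\in\left\{\tfrac12,\tfrac32\right\}\ \text{ and }\ b\in\tfrac14\Z\setminus\Z .
\]
\end{enumerate}
\end{theorem}

For coprime $p\geq2$ and $q\geq1$, say that $x_0$ is a \emph{$(p,q)$ singularity} if $G_\mu(x)$ equals a real polynomial plus $c(x-x_0)^{q/p}(1+o(1))$, with $c\neq0$, as $x\to x_0$ in $\C_+$. The smallest exponent at $x_0$ is then $q/p$, and we get the following.

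\begin{corollary}
A $(p,q)$ singularity is possible only if $p=2$, or $p=3$ and $q$ is even, or $(p,q)$ is one of $(3,1)$, $(3,5)$, $(5,2)$. In particular none occurs with $p,q\geq4$. This excludes the tricritical Ising point $(4,5)$ and all higher members of the unitary series.
\end{corollary}

The bound on the number of sheets is sharp.

\begin{theorem}\label{thm:sharp}
Each of the values $\ell=1,\dots,6$ occurs at a zero of the limiting density of $M_1$ in some model \eqref{model}. For every $k\geq1$, so do the endpoint exponent $2k+\frac12$ and the interior pairs
\[
(2k,2k),\quad \left(\tfrac13,\tfrac13\right),\quad \left(\tfrac25,\tfrac25\right),\quad
\left(\tfrac12,k-\tfrac12\right),\quad \left(\tfrac12,k-\tfrac14\right).
\]
\end{theorem}

Our method also shows that the exponents $\frac13$ and $\frac53$ of \cite{MS} remain the only exceptional ones when the source has any finite number of distinct eigenvalues.

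\begin{theorem}\label{thm:source}
Let $V$ be a real polynomial of even degree with positive leading coefficient, and let $B_n$ be Hermitian matrices with eigenvalues in a fixed finite set. Let $\mu$ be a limiting eigenvalue distribution for the ensemble $Z_n^{-1}e^{-n\Tr(V(M)-MB_n)}dM$. Then $\ell\leq3$ on $\supp\mu$. The exponent at an endpoint is $k/2$ with $k$ odd. At an interior zero the two exponents are equal, and their value is $\frac13$, $\frac53$ or an even integer.
\end{theorem}

\subsection{Non-intersecting paths}

The positions at time $t$ of the paths from the spectrum of $M_1$ to that of $M_2$ are the eigenvalues of $(1-t)M_1+tM_2$ plus a Hermitian Brownian bridge. The large $n$ form of this interpolation goes back to Matytsin \cite{Ma}, Guionnet and Zeitouni \cite{GZ}, and Guionnet \cite{Gu}. We only need its definition.

Let $(S_t)_{0\leq t\leq1}$ be a semicircular family, free from $(A,B)$, with $\tau(S_tS_{t'})=t(1-t')$ for $t\leq t'$. Put
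\begin{equation}\label{Ct}
C_t=(1-t)A+tB+S_t .
\end{equation}
For $0<t<1$ the law of $C_t$ has a continuous density $\rho_t$, see \cite{Bi1}. We relate these densities to the function
\begin{equation}\label{h}
h(x,y)=1-\tau\big((x-A)^{-1}(y-B)^{-1}\big),
\end{equation}
whose zeros make up the non-physical part of the spectral curve.

\begin{theorem}\label{thm:paths}
Let $(A,B)$ be a positive solution.
\begin{enumerate}
\item[\rm (a)] For $x,y\in\C_+$,
\begin{equation}\label{expformula}
h(x,y)=\exp\left(-\int_0^1\!\!\int_\R\frac{\rho_t(s)\,ds\,dt}{\big((1-t)x+ty-s\big)^2}\right).
\end{equation}
In particular, $h$ has no zeros in $\C_+\times\C_+$ or in $\C_-\times\C_-$.
\item[\rm (b)] Let $0<t<1$ and $z\in\R$. On the line $(1-t)x+ty=z$, the function $h$ has at most one zero with $x\in\C_-$ and $y\in\C_+$. It has one if $\rho_t(z)>0$, and none if $z\notin\supp\rho_t$.
\end{enumerate}
\end{theorem}

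Part (b) is analogous to a property of the cloud curves of Kenyon and Okounkov \cite{KO}.

\begin{remark}
We do not prove that every entry of the list in Theorem~\ref{thm:main} is attained. Among positive solutions, Theorem~\ref{thm:sharp} and Remark~\ref{rem:meta} leave open the endpoint exponents $k/3$ with $k\geq4$, the pair $(\frac53,\frac53)$, and the pairs with $a=\frac32$. The list for the ensembles \eqref{model} themselves may be shorter than the list for positive solutions. Positivity of $\tau$ is essential, and our theorems say nothing about formal matrix integrals or integrals over complex contours for which it fails.
\end{remark}

\section{Loop equations and the Riemann surface}

\subsection{Passing to the limit}

The following argument is of a standard type, compare \cite{GM}.

\begin{proposition}\label{prop:limit}
The empirical eigenvalue distributions of $M_1$ in \eqref{model} form a tight sequence. Every subsequential limit in law is almost surely the law of $A$ in a positive solution.
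\end{proposition}

\begin{proof}
After a rescaling $(M_1,M_2)\mapsto(\lambda M_1,M_2/\lambda)$ we may assume that $xV'(x)$ and $xW'(x)$ are at least $cx^2-C$ with $c>1$. Let $\tau_n=\frac1n\Tr$. Let $\Delta_P$ be the right side minus the left side of \eqref{loopA}, evaluated at $(M_1,M_2,\tau_n)$. If $F$ is a polynomial in normalized traces, integration by parts gives
\begin{equation}\label{ibp}
\mathbb E[\Delta_PF]=-n^{-2}\,\mathbb E[d_PF],
\end{equation}
where $d_PF$ is the derivative of $F$ with respect to $M_1$ in the direction $P$. The same holds for \eqref{loopB}.

For even $k$ put $m_k=\tau_n(M_1^k+M_2^k)$. Take $P=M_1^{k-1}$ in the first equation and $P=M_2^{k-1}$ in the second. By the H\"older and Young inequalities, $\tau_n(M_1^{k-1}M_2+M_2^{k-1}M_1)\leq m_k$. Hence, up to the two terms $\Delta_P$, which have mean zero,
\begin{equation}\label{moments}
(c-1)m_k\leq Cm_{k-2}+\sum_{l=1,2}\ \sum_{i+j=k-2}\big|\tau_n(M_l^i)\,\tau_n(M_l^j)\big| .
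\end{equation}
Each term of the sum is at most $m_{k-2}$. By induction $\mathbb E\,m_k$ is bounded in $n$, and then so are all moments of all normalized traces. Taking $F=\overline{\Delta_P}$ in \eqref{ibp} gives $\mathbb E|\Delta_P|^2=O(n^{-2})$.

Thus the traces are jointly tight, and any limit is almost surely a tracial state that satisfies \eqref{loopA}, \eqref{loopB} and \eqref{moments} exactly. We estimate the odd moments in \eqref{moments} by the Cauchy--Schwarz inequality, and get $m_k\leq C'\sum m_im_j$, with the sum over even $i,j$ such that $i+j=k-2$. Comparison with the Catalan numbers gives $m_k\leq R^k$ for $k\geq2$. So $A$ and $B$ are bounded in the GNS representation.
\end{proof}

\subsection{The Riemann surface}

The loop equations remain valid when $P$ contains resolvents of self-adjoint linear combinations of the variables. This follows by expansion for large spectral parameters and analytic continuation in each parameter. We put
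\[
\alpha=(x-A)^{-1},\qquad \beta=(y-B)^{-1},
\]
so that $\partial_A\alpha=\alpha\otimes\alpha$. The factorization \eqref{E} is known in the physics literature \cite{Ey}.

\begin{lemma}\label{lem:curve}
Under the assumptions of Theorem~\ref{thm:main}, the function
\begin{equation}\label{E}
E(x,y)=\big(y-Y(x)\big)\big(x-X(y)\big)\,h(x,y)
\end{equation}
is a polynomial, and $\partial_yE(x,Y(x))\neq0$ for large $x$. The functions $X$ and $Y$ are algebraic. They have continuous boundary values on $\R$ from $\C_\pm$, with $\pm\Im X_\pm\geq0$ and $\Im Y_\pm=\pm\pi\rho$, where $\rho$ is the density of $\mu$.
\end{lemma}

\begin{proof}
Equation \eqref{loopA} with $P=\alpha\beta$ reads $\tau((V'(A)-B)\alpha\beta)=\tau(\alpha)\tau(\alpha\beta)$. Since $\beta B=y\beta-1$, it can be rewritten as
\begin{equation}\label{half}
\big(y-Y(x)\big)h(x,y)=y-V'(x)+\tau\left(\frac{V'(x)-V'(A)}{x-A}\,\beta\right).
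\end{equation}
So $E$ is a polynomial in $x$ of degree at most $\deg V$. By symmetry it is a polynomial in $y$ of degree at most $\deg W$, and hence a polynomial in both variables.

As $y\to\infty$ we have $E\sim-yW'(y)$, so the leading coefficient of $E$ in $y$ is a non-zero constant. The root $Y(x)$ is therefore algebraic and locally bounded, and the same holds for $X$. The claims about boundary values follow from Puiseux's theorem and Stieltjes inversion. Finally, as $x\to\infty$ we have $h(x,Y(x))\to1$, while $X(Y(x))$ grows faster than $x$ because $V$ and $W$ are not both quadratic. This gives $\partial_yE(x,Y(x))\neq0$.
\end{proof}

\section{The time evolution}\label{sec:time}

\subsection{Loop equations along the paths}

We use two facts from \cite[Section 3]{Vo}. A semicircular family satisfies the loop equations of its Gaussian potential. The loop equations of a family remain valid if $P$ also contains variables that are free from the family, these being treated as constants.

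Let $0<t<t'<1$. Then $(A,B,S_t,S_{t'})$ satisfies the loop equations for the sum of $V(A)+W(B)-AB$ and the Gaussian potential of $(S_t,S_{t'})$. Loop equations are covariant under linear changes of variables. In the variables $(A,C_t,C_{t'},B)$ the potential is
\[
V(A)-\frac{A^2}2+W(B)-\frac{B^2}2+\frac{(C_t-A)^2}{2t}+\frac{(C_{t'}-C_t)^2}{2(t'-t)}+\frac{(B-C_{t'})^2}{2(1-t')} .
\]
With derivatives taken in these variables, we obtain
\begin{align}
\tau\left(\Big(V'(A)-A+\frac{A-C_t}{t}\Big)P\right)&=\tau\otimes\tau(\partial_AP),\label{chainA}\\
\tau\left(\Big(\frac{C_t-A}{t}+\frac{C_t-C_{t'}}{t'-t}\Big)P\right)&=\tau\otimes\tau(\partial_{C_t}P).\label{chainC}
\end{align}
The same equations hold for $t'=1$, in the variables $(A,C_t,B)$.

\subsection{Factorization at an intermediate time}

\begin{definition}
For $0\leq t\leq t'\leq1$ we define
\[
h_{t,t'}(z,z')=1-(t'-t)\,\tau\big((z-C_t)^{-1}(z'-C_{t'})^{-1}\big).
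\]
In particular $h_{0,1}=h$.
\end{definition}

\begin{lemma}\label{lem:factor}
Let $s\mapsto z_s$ be an affine function and let $0<t<t'\leq1$. If $z_s$ is outside the spectrum of $C_s$ for $s=0,t,t'$, then
\begin{equation}\label{factor}
h_{0,t'}(z_0,z_{t'})=h_{0,t}(z_0,z_t)\,h_{t,t'}(z_t,z_{t'}).
\end{equation}
\end{lemma}

\begin{proof}
Write $\gamma_s=(z_s-C_s)^{-1}$ and $F=\gamma_t\gamma_{t'}$. We first use \eqref{chainA} with $P=[\gamma_0,F]=[A,\gamma_0F\gamma_0]$. Here $\partial_AP=\gamma_0\otimes\gamma_0F-F\gamma_0\otimes\gamma_0$, so the right side vanishes. On the left side the functions of $A$ contribute nothing. Hence $\tau([C_t,\gamma_0]F)=0$, which means that
\begin{equation}\label{commute}
\tau(\gamma_t^{-1}\gamma_0\gamma_t\gamma_{t'})=\tau(\gamma_0\gamma_{t'}).
\end{equation}
Because $z_s$ is affine in $s$,
\[
t(t'-t)\Big(\frac{C_t-A}{t}+\frac{C_t-C_{t'}}{t'-t}\Big)=(t'-t)\gamma_0^{-1}+t\gamma_{t'}^{-1}-t'\gamma_t^{-1}.
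\]
So \eqref{chainC} with $P=\gamma_0\gamma_t\gamma_{t'}$, together with \eqref{commute}, gives
\[
(t'-t)\tau(\gamma_t\gamma_{t'})+t\,\tau(\gamma_0\gamma_t)-t'\tau(\gamma_0\gamma_{t'})
=t(t'-t)\,\tau(\gamma_0\gamma_t)\,\tau(\gamma_t\gamma_{t'}).
\]
This is \eqref{factor}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:paths}\,{\rm(a)}]
Let $0<T\leq1$, and let $z_s$ be affine with $z_0,z_T\in\C_+$. Then $\gamma_s$ is norm continuous on $[0,T]$. The function $f(t)=h_{0,t}(z_0,z_t)$ is continuous with $f(0)=1$, and by \eqref{factor}
\[
\frac{f(t')-f(t)}{t'-t}=-f(t)\,\tau(\gamma_t\gamma_{t'}),\qquad 0<t<t'\leq T.
\]
Hence $f'=-\tau(\gamma_t^2)f$, and $f(T)=\exp\big(-\int_0^T\tau(\gamma_t^2)\,dt\big)$. For $T=1$ this is \eqref{expformula}. The lower half-plane follows by complex conjugation.
\end{proof}

The proof applies to every $T$, and also with the direction of time reversed. Therefore
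\begin{equation}\label{zerofree}
h_{0,t}\text{ and }h_{t,1}\text{ have no zeros in }\C_+\times\C_+\text{ or in }\C_-\times\C_- .
\end{equation}

\subsection{Zeros on a real line}

Fix $0<t<1$ and put $v=t(1-t)$ and $D=(1-t)A+tB$. We recall Biane's subordination results \cite{Bi1,Bi2} for the sum of $D$ and the free semicircular element $S_t$ of variance $v$. There is a homeomorphism $z\mapsto w(z)$ from $\overline{\C_+}$ onto the closure of $\{w\in\C_+: v\,\tau(|w-D|^{-2})<1\}$, which is inverse to
\begin{equation}\label{sub}
w\mapsto z=w+v\,\tau\big((w-D)^{-1}\big).
\end{equation}
On the real line $\Im w(z)=\pi v\rho_t(z)$. For $z\in\C_+$, the conditional expectation of $(z-C_t)^{-1}$ onto the algebra generated by $D$ is $(w(z)-D)^{-1}$. By freeness, this is also its conditional expectation onto the algebra generated by $A$ and $B$.

\begin{lemma}\label{lem:blaschke}
Let $w\in\C_+$, $r=(w-D)^{-1}$ and $g=\tau(r)$. Suppose that $w+vg$ is real. Put
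\[
b_+(y)=1-(1-t)\tau(r\beta),\qquad b_-(y)=1-(1-t)\tau(r^*\beta),\qquad
\eta=v\,\tau(Brr^*)+(1-t)\bar g .
\]
Then $\eta\in\C_+$ and
\begin{equation}\label{blaschke}
(y-\bar\eta)\,b_-(y)=(y-\eta)\,b_+(y).
\end{equation}
\end{lemma}

\begin{proof}
We have $\eta\in\C_+$ because $\tau(Brr^*)$ is real and $\Im g<0$. We use \eqref{loopB} with $P=[B,K]$ and $K=r\beta r^*$. Write $k_+=\tau(r\beta)$, $k_-=\tau(r^*\beta)$ and $T=\tau(BK)$.

The left side of \eqref{loopB} is $\tau([B,A]K)$. After multiplication by $1-t$ it becomes
\begin{equation}\label{lhs}
\tau([B,D]K)=(w-\bar w)T+y(k_+-k_-)-(g-\bar g).
\end{equation}
The right side is $\sum\big(\tau(BK_1)\tau(K_2)-\tau(K_1)\tau(K_2B)\big)$, where
\[
\sum K_1\otimes K_2=\partial_BK=t\,r\otimes K+r\beta\otimes\beta r^*+t\,K\otimes r^* .
\]
Thus it equals
\begin{equation}\label{rhs}
-t(g-\bar g)T+\bar gk_+-gk_-+t\,\tau(K)\,\tau\big(B(r-r^*)\big).
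\end{equation}
Since $r-r^*=(\bar w-w)rr^*$, the last term is $t(k_+-k_-)\tau(Brr^*)$.

We equate \eqref{lhs} with $1-t$ times \eqref{rhs}. The coefficient of $T$ is $w-\bar w+v(g-\bar g)=0$, and what remains is
\[
\big(y-v\,\tau(Brr^*)\big)(k_+-k_-)=g\,b_--\bar g\,b_+ .
\]
Since $(1-t)(k_+-k_-)=b_--b_+$, this is \eqref{blaschke}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:paths}\,{\rm(b)}]
We parametrize the line by $y\in\C_+$, with $x=(z-ty)/(1-t)\in\C_-$.

Suppose that $\rho_t(z)>0$. Then $w=w(z)\in\C_+$ and Lemma~\ref{lem:blaschke} applies. We use \eqref{factor} with $t'=1$, $z_0=x-i\varepsilon$ and $z_1=y$, and let $\varepsilon\downarrow0$. Then $z_t$ tends to $z$ from below, and subordination gives
\[
h(x,y)=\big(1-t\,\tau(\alpha r^*)\big)\,b_-(y)=\big(1-t\,\tau(\alpha r^*)\big)\,b_+(y)\,\frac{y-\eta}{y-\bar\eta}.
\]
As a function of $x\in\C_-$, the first factor is the locally uniform limit of $h_{0,t}(x,z-i\varepsilon)$, and it tends to $1$ at infinity. By \eqref{zerofree} and Hurwitz's theorem it has no zeros. In the same way $b_+(y)=\lim h_{t,1}(z+i\varepsilon,y)$ has no zeros in $\C_+$. So $y=\eta$ is the only zero.

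Suppose that $z\notin\supp\rho_t$. Then $h(x,y)=h_{0,t}(x,z)h_{t,1}(z,y)$. Neither factor vanishes, by Hurwitz's theorem, where we approach $z$ from below in the first factor and from above in the second.

These two cases cover a dense set of real $z$. If there were two zeros for some $z$, then by Rouch\'e's theorem there would be two for all nearby $z$, which is impossible.
\end{proof}

\section{Local analysis at a branch point}\label{sec:local}

\subsection{Cells and chains}

Fix $x_0\in\supp\mu$, and put $y_0=Y_+(x_0)$ and $\ell=\ell(x_0)$. The Puiseux series of $Y$ defines an analytic map
\[
u\mapsto(x(u),y(u)),\qquad x(u)=x_0+u^\ell,
\]
from a small disk into the curve $E=0$. It is injective because $\ell$ is minimal. Let $m\geq1$ be the order of vanishing of $y(u)-y_0$. We shrink the disk whenever necessary.

The sets $\Im x=0$ and $\Im y=0$ consist of finitely many analytic \emph{arcs} from the origin. Any two of them coincide or meet only at the origin. They divide the disk into curvilinear sectors, possibly of zero opening, which we call \emph{cells}. By Lemma~\ref{lem:curve}, $\partial_yE\neq0$ on the punctured disk. So exactly one of the three factors in \eqref{E} vanishes on each cell. We say that the cell is of \emph{type $A$} if $y=Y(x)$, of \emph{type $B$} if $x=X(y)$, and of \emph{type $h$} if $h=0$. Analytic continuation gives the following rule.

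\begin{itemize}
\item[$(*)$] Type $A$ is preserved across an arc on which $\Im x\neq0$. Type $B$ is preserved across an arc on which $\Im y\neq0$.
\end{itemize}

By injectivity, $y=Y(x)$ holds in exactly one of the $\ell$ sectors where $\Im x>0$. We call this sector $\cA$. Its opening is $\pi/\ell$, and $\Im y=\pi\rho(x)$ on its two boundary arcs.

\begin{lemma}\label{lem:bulk}
If $\rho(x_0)>0$, then $\ell=1$.
\end{lemma}

\begin{proof}
Here $\Im y>0$ in the whole disk. By $(*)$ no cell is of type $B$. By Theorem~\ref{thm:paths}(a), every sector with $\Im x>0$ is then of type $A$. So there is only one such sector.
\end{proof}

From now on $\rho(x_0)=0$. Then $y_0$ is real, and we translate the coordinates so that $x_0=y_0=0$. The identity $x=X(y)$ holds in at most one of the $m$ sectors where $\Im y<0$. If there is such a sector we call it $\cB$. Its opening is $\pi/m$.

\begin{definition}
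A cell is \emph{liquid} if it is of type $h$ and $\Im x<0<\Im y$ on it. An arc is \emph{real} if both $x$ and $y$ are real on it.
\end{definition}

\begin{lemma}\label{lem:cross}
\begin{enumerate}
\item[\rm (a)] Beyond a non-real boundary arc of $\cA$ or $\cB$ lies a liquid cell.
\item[\rm (b)] A non-real boundary arc of a liquid cell is a boundary arc of $\cA$ or $\cB$.
\end{enumerate}
\end{lemma}

\begin{proof}
On a non-real boundary arc of $\cA$ we have $\Im y>0$, so $\Im x<0<\Im y$ in the next cell. That cell is not of type $A$, since $\Im Y_-\leq0$. It is not of type $B$, by $(*)$. So it is liquid. The argument for $\cB$ is the same.

Now consider a non-real boundary arc of a liquid cell. If $\Im x=0<\Im y$ on it, then the next cell is mapped into $\C_+\times\C_+$. That cell is not of type $h$, by Theorem~\ref{thm:paths}(a), and not of type $B$, by $(*)$. So it lies in $\cA$. If $\Im x<0=\Im y$ on the arc, then the next cell is mapped into $\C_-\times\C_-$, and for the same reasons it lies in $\cB$.
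\end{proof}

Start in $\cA$ and go around the origin in both directions, stopping at real arcs. By Lemma~\ref{lem:cross} we obtain a \emph{chain} in which liquid cells, all denoted by $\cL$, alternate with the sectors $\cA$ and $\cB$. Each of these two sectors occurs at most once.

If there is no real arc, the chain is \emph{closed} and has total opening $2\pi$. It is $\cA\cL$ or $\cA\cL\cB\cL$.

If there is a real arc, we rotate $u$ so that this arc lies on the real axis. Then $x(u)=\pm u^\ell$ and $y(u)$ have real coefficients. By injectivity, the real arcs are exactly the two halves of the real axis. The chain is then \emph{open} and fills a half-disk. It contains a liquid cell because $x_0\in\supp\mu$. Up to reversal it is one of
\begin{equation}\label{open}
\cA\cL,\qquad \cL\cA\cL,\qquad \cA\cL\cB,\qquad \cL\cA\cL\cB,\qquad \cA\cL\cB\cL,\qquad \cL\cA\cL\cB\cL .
\end{equation}
The point $x_0$ is an endpoint of the support exactly when $\cA$ is at an end of an open chain.

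We will use the following facts about openings. A liquid cell has opening at most $\pi/\max(\ell,m)$. If $\Im x=0$ on both of its boundary arcs, then its opening is $\pi/\ell$, and so $m\leq\ell$. If $\Im y=0$ on both, then its opening is $\pi/m$, and so $\ell\leq m$.

\subsection{The critical time}

Suppose that $\ell=m$ and that some liquid cell has the full opening $\pi/\ell$. In that cell $\arg x$ sweeps out $(-\pi,0)$ while $\Im y>0$. So $y/x$ tends to a negative limit as $u\to0$. There is then a unique \emph{critical time} $t^*\in(0,1)$ at which the order of the branch point of $(1-t)x+ty$ jumps:
\begin{equation}\label{zstar}
z(u)=(1-t^*)x(u)+t^*y(u)=d\,u^k+O(u^{k+1}),\qquad d\neq0,\quad k>\ell .
\end{equation}
Note that $z\not\equiv0$, because $Y$ is not an affine function. The function $z$ is real on $2k$ curves from the origin. We call their tangent directions \emph{critical directions}. They are spaced by $\pi/k$, and the sign of $z$ alternates from one to the next.

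\begin{lemma}\label{lem:critical}
At most one positive and at most one negative critical direction lies strictly inside the opening of a liquid cell.
\end{lemma}

\begin{proof}
Otherwise two different curves, on which $z$ has the same sign, would lie in liquid cells near the origin. For every small $z$ of that sign, $h$ would have two different zeros in $\C_-\times\C_+$ on the line $(1-t^*)x+t^*y=z$. This contradicts Theorem~\ref{thm:paths}(b).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

The analyticity of $\rho$ follows from Lemma~\ref{lem:bulk}. At a zero of $\rho$, if $\Im y$ vanishes to order $j$ in $|u|$ along a boundary arc of $\cA$, then the exponent on that side is $j/\ell$.

Two situations are immediate. If $\ell=1$, then $\rho$ is analytic and non-negative, and both exponents equal the same even integer. This includes the closed chain $\cA\cL$. If $\ell=2$ and $x_0$ is an endpoint, then the exponent is $j/2$, where $u^j$ is the first odd power in the real series $y(u)$. This includes the open chain $\cA\cL$. We now go through the other chains, assuming $\ell\geq2$.

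\medskip\noindent\emph{The closed chain $\cA\cL\cB\cL$.}
The openings give $2\leq\frac1\ell+\frac1m+\frac2{\max(\ell,m)}$. So $(\ell,m)$ is $(3,1)$, $(2,1)$ or $(2,2)$.

For $(3,1)$, both liquid cells have opening $\pi/3$, and $\cA$ is the middle third of the sector $\Im y>0$. The exponents are $(\frac13,\frac13)$.

For $\ell=2$ we take $\cA$ to be the first quadrant. We have $\Im x<0$ in the liquid cells and on the boundary arcs of $\cB$. So the negative real and negative imaginary axes, where $\Im x=0$, lie inside $\cB$. Hence $\Im y$ changes sign at the origin along both axes. It vanishes to odd order on each, and both exponents are halves of odd integers. If $m=1$, the leading term of $y$ cannot be real on both axes, and so $a=\frac12$.

If $\ell=m=2$, the openings of the liquid cells are the second and fourth quadrants, and \eqref{zstar} applies. For $k\geq5$ each of these quadrants contains two critical directions. For $k=4$ they contain two opposite directions, and these have the same sign. Lemma~\ref{lem:critical} therefore gives $k=3$. Since $\Im y=\Im z/t^*$ on the axes, and $du^3$ is not real on both of them, $a=\frac32$.

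\medskip
For the open chains, let $\varphi\in[0,\pi]$ be the angle measured from the end of the chain that is written first. Then $\Im u^j=\pm|u|^j\sin j\varphi$, with a sign that does not depend on $\varphi$. In particular, $\Im y$ has the same sign near both ends if $m$ is odd, and opposite signs if $m$ is even. When \eqref{zstar} applies, the critical directions are $\varphi=l\pi/k$ with $l\in\Z$, and their signs depend on the parity of $l$.

\medskip\noindent\emph{The chain $\cL\cA\cL$.}
All three openings are $\pi/\ell$, so $\ell=3$ and $m\leq3$. Also $m$ is odd. For $m=1$ the exponents are $(\frac13,\frac13)$. For $m=3$ we use Lemma~\ref{lem:critical} with the openings $(0,\frac\pi3)$ and $(\frac{2\pi}3,\pi)$. The directions $l=1$ and $l=k-1$ lie inside them, so $k$ is odd. The direction $l=2$ cannot lie inside as well, so $k\leq6$. Hence $k=5$, and the exponents are $(\frac53,\frac53)$.

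\medskip\noindent\emph{The chain $\cA\cL\cB$.}
Here $x_0$ is an endpoint, and $\frac1\ell+\frac1m\leq1\leq\frac1\ell+\frac1m+\frac1{\max(\ell,m)}$. Either $\ell=2$, which was treated above, or $(\ell,m)$ is $(3,2)$, $(4,2)$ or $(3,3)$. The first two give the exponents $\frac23$ and $\frac12$.

For $(3,3)$, let $u^j$ be the first power in $y(u)$ with $j$ not divisible by $3$. The exponent is $j/3$. On the ray $\varphi=\frac{2\pi}3$ we have $\Im x=0$, so this ray lies inside $\cB$. Thus $\Im y$ is positive for $\varphi=\frac\pi3$ and negative for $\varphi=\frac{2\pi}3$. So $\sin\frac{j\pi}3$ and $\sin\frac{2j\pi}3$ have opposite signs, which means that $j$ is even.

\medskip\noindent\emph{The chain $\cL\cA\cL\cB$.}
Now $m$ is even, $m\leq\ell$, and $\frac2\ell+\frac1m\leq1\leq\frac3\ell+\frac1m$. So $(\ell,m)$ is $(4,2)$, $(5,2)$, $(6,2)$ or $(4,4)$. The boundary arcs of $\cA$ are $\varphi=\frac\pi\ell$ and $\varphi=\frac{2\pi}\ell$.

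The cases $(5,2)$ and $(6,2)$ give $(\frac25,\frac25)$ and $(\frac13,\frac13)$. The case $(4,2)$ gives $(\frac12,\frac j4)$, where $u^j$, $j\geq3$, is the first odd power in $y(u)$. Such a power exists because $\ell$ is minimal.

In the case $(4,4)$ the liquid openings are $(0,\frac\pi4)$ and $(\frac\pi2,\frac{3\pi}4)$. Since $k\geq5$, each contains a critical direction. By Lemma~\ref{lem:critical} each contains exactly one, and the two values of $l$ have opposite parity. In the first opening $l=1$, and this forces $k\leq8$. For $k=5,6,7,8$, the sets of values of $l$ in the second opening are
\[
\{3\},\qquad\{4\},\qquad\{4,5\},\qquad\{5\}.
\]
Hence $k=6$. The exponents are $(\frac32,\frac j4)$ with $j\geq7$ odd.

\medskip\noindent\emph{The chain $\cA\cL\cB\cL$.}
Here $x_0$ is an endpoint. Read backwards, this is the previous chain with the roles of $x$ and $y$ exchanged. So either $\ell=2$, or $\ell=m=4$ and $k=6$. In the second case $\sin k\varphi\neq0$ on the boundary arc $\varphi=\frac\pi4$ of $\cA$, and the exponent is $\frac32$.

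\medskip\noindent\emph{The chain $\cL\cA\cL\cB\cL$.}
The two outer cells give $\ell=m$. Then $\frac4\ell\leq1\leq\frac5\ell$ and $m$ is odd, so $\ell=5$. All three liquid cells have opening $\frac\pi5>\frac\pi k$, and each contains a critical direction. By Lemma~\ref{lem:critical} this chain does not occur.

\medskip
All chains have been considered, and Theorem~\ref{thm:main} follows. \qed

\subsection{Proof of Theorem~\ref{thm:source}}

We repeat the proof of Proposition~\ref{prop:limit} with $m_k=\tau_n(M^k)$ and the bound $|\tau_n(M^{k-1}B_n)|\leq\varepsilon m_k+C_\varepsilon m_{k-2}$. It shows that $\mu$ is the law of $A$ for a bounded pair $(A,B)$ that satisfies \eqref{loopA}, where the spectrum of $B$ lies in a finite set $\{b_1,\dots,b_s\}$. By \eqref{half},
\[
E(x,y)=\big(y-Y(x)\big)\,h(x,y)\prod_{j=1}^s(y-b_j)
\]
is a polynomial that is monic in $y$. Also $\partial_yE(x,Y(x))\neq0$ for large $x$. This replaces Lemma~\ref{lem:curve}.

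In Section~\ref{sec:time}, the loop equation for $B$ was used only for commutators $P=[B,K]$. For these it follows, with $W=0$, from the equations for the other variables. Indeed, let $X_i$ run over $A$, $B$ and the semicircular variables in use, and let $\xi_i$ be the factor in front of $P$ in the equation for $X_i$. Then $\sum_i[\xi_i,X_i]=0$, and so $\sum_i\tau(\xi_i[X_i,K])=0$. Also $\sum_i\tau\otimes\tau(\partial_{X_i}[X_i,K])=0$, because for a monomial $K$ the sum telescopes. Hence Theorem~\ref{thm:paths} holds for $(A,B)$.

The local analysis now applies, and there are no cells of type $B$. The only chains left are the closed chain $\cA\cL$ and the open chains $\cA\cL$ and $\cL\cA\cL$. They give $\ell=1,2,3$ and the stated exponents. \qed

\section{Examples}

\subsection{Two families of equilibrium measures}

Fix $k\geq1$, and consider the probability measures $\sigma$ with densities
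\begin{align}
&c\,s^{2k}\sqrt{(s-a)(1-s)} &&\text{on }[a,1], && a\leq-1,\label{famI}\\
&c\,s^{2k}\,|s-e|\sqrt{|R(s)|} &&\text{on }[a,-1]\cup[0,1], && a<-1.\label{famII}
\end{align}
Here $R(s)=(s-a)(s+1)s(s-1)$, and $e\in(-1,0)$ is determined by $\int_{-1}^0s^{2k}(s-e)\sqrt{R(s)}\,ds=0$. The density vanishes at the origin with exponent $\kappa=2k$ in \eqref{famI} and $\kappa=2k+\frac12$ in \eqref{famII}. For $j<\kappa+1$ we put $g_j=\int s^{-j}d\sigma(s)$.

\begin{lemma}\label{lem:families}
Each such $\sigma$ is the equilibrium measure of a polynomial $U$ of even degree at least four, with positive leading coefficient. If $\kappa>2$, then in either family $a$ can be chosen so that $g_3<0$, and also so that $g_3=0$.
\end{lemma}

\begin{proof}
Let $F(w)$ be $\pi c\,w^{2k}\sqrt{(w-a)(w-1)}$ in the first case, and $\pi c\,w^{2k}(w-e)\sqrt{R(w)}$ in the second. We take the branch that is analytic off $\supp\sigma$ and positive for large $w>0$. Let $U'/2$ be the polynomial part of $F$ at infinity. Then $G_\sigma=U'/2-F$.

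The derivative of $U(w)-2\int\log|w-s|\,d\sigma(s)$ on the real line is zero on the support and $2F$ elsewhere. Now $F$ is positive to the right of the support and negative to the left. In the gap it is first positive and then negative, with integral zero. So the Euler--Lagrange conditions hold.

In \eqref{famI} we have $g_3=0$ for $a=-1$ and $g_3<0$ for $a<-1$. In \eqref{famII} we have $g_3>0$ for $a$ close to $-1$. As $a\to-\infty$, the contribution of $[0,1]$ to $g_3/c$ is $O(|a|^{1/2})$, while that of $[a,-1]$ is negative and of larger order. The claim follows by continuity.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sharp}}

The computation below follows the analysis of Gaussian perturbations in \cite{CKLW}, applied to the measures of Lemma~\ref{lem:families}. For $v>0$ take
\[
V(x)=\frac{x^2}{2v},\qquad W(y)=U(vy)+\frac{vy^2}2 .
\]
Then $V(x)+W(y)-xy=U(vy)+(x-vy)^2/(2v)$. So $M_1$ is the sum of a matrix from the one-matrix model with potential $U$ and an independent GUE matrix. Its limiting distribution $\mu$ is the free convolution of $\sigma$ with the semicircle law of variance $v$. By subordination, as in \eqref{sub},
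\[
x=w+vG_\sigma(w),\qquad Y(x)=\frac{w(x)}v,\qquad \rho(x)=\frac{\Im w(x)}{\pi v}.
\]

Let $v\leq v^*=1/g_2$. Then the range of $w(\cdot)$ contains the positive imaginary axis, and so $w(x_0)=0$ at $x_0=vG_\sigma(0)$. For small $w\in\C_+$,
\begin{equation}\label{xw}
x-x_0=\Phi(w)-ic'w^\kappa\big(1+O(w)\big),\qquad c'>0 .
\end{equation}
Here $\Phi$ is a real polynomial. Its terms of degree less than $\kappa$ are those of
\[
(1-v/v^*)\,w-vg_3w^2-vg_4w^3-\cdots .
\]
A local parameter on the curve is $w$ in the case \eqref{famI} and $w^{1/2}$ in the case \eqref{famII}. So $m=1$ or $m=2$, respectively, and $\ell$ is the order of \eqref{xw} in this parameter.

If $v<v^*$, then \eqref{xw} has a non-zero linear term and the exponent $\kappa$ is preserved. This gives $(2k,2k)$ with $\ell=1$, and the endpoint exponent $2k+\frac12$ with $\ell=2$. For $v=v^*$ we distinguish three cases.

\begin{enumerate}
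\item If $\kappa=2$, the coefficient of $w^2$ in \eqref{xw} is not real. The exponents are $(\frac12,\frac12)$.

\item If $\kappa>2$ and $g_3<0$, then $x-x_0\sim v|g_3|w^2$. For $x<x_0$ we have $\arg w\to\frac\pi2$, and the exponent is $\frac12$. For $x>x_0$ we have $\arg w\to0$. The imaginary part of \eqref{xw} then gives $2v|g_3|\Re w\,\Im w\sim c'(\Re w)^\kappa$, and the exponent is $(\kappa-1)/2$. We obtain $(\frac12,k-\frac12)$ for $k\geq2$ from \eqref{famI}, and $(\frac12,k-\frac14)$ for $k\geq1$, with $\ell=4$, from \eqref{famII}.

\item If $\kappa>2$ and $g_3=0$, then \eqref{xw} has order $\min(\kappa,3)$ in $w$, since $g_4>0$ when $\kappa>3$. For $\kappa=4$, $\frac52$ and $\frac92$ we find $(\ell,m)=(3,1)$, $(5,2)$ and $(6,2)$. By Section~\ref{sec:local} the exponents are $(\frac13,\frac13)$, $(\frac25,\frac25)$ and $(\frac13,\frac13)$.
\end{enumerate}
This proves Theorem~\ref{thm:sharp}. \qed

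\begin{remark}\label{rem:meta}
Replace $s^{2k}|s-e|$ by $|s|^{2k-1}$ in \eqref{famII}, so that $\kappa=2k-\frac12$. The identity $G_\sigma=U'/2-F$ still holds, now with $F=\pi c\,w^{2k-1}\sqrt{R}$, although $\sigma$ is no longer an equilibrium measure. If $H$ has law $\sigma$ and $S$ is a free standard semicircular element, then $(H+\sqrt v\,S,\,H/v)$ is a positive solution. The same computation gives the endpoint exponents $2k-\frac12$ and $\frac23$, and the pairs $(\frac12,k-\frac34)$ with $k\geq2$.
\end{remark}

\end{document}
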